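\documentclass[11pt]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Po}{\mathcal P^{\mathrm{ord}}}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Nc}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\leg}[2]{\bigl(\tfrac{#1}{#2}\bigr)}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Elliptic curves with equal point counts at infinitely many primes]{Elliptic curves with the same number of points\\ modulo infinitely many primes}
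\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two elliptic curves $E$ and $E'$ defined over $\Q$ are expected to have the same number of points modulo infinitely many primes. We prove that, for every pair $E,E'$, this holds after replacing $E'$ by its quadratic twist by any squarefree integer outside an exceptional set of density zero, all of whose elements have the same sign. In particular, it holds for $E'$ or for its twist by $-1$. We also prove that two curves without CM whose reductions are ordinary quadratic twists at one prime $p\geq 5$ have this property at infinitely many primes. These results control the field of definition of the exceptional isogenies whose existence over $\overline\F_p$ was established by Charles. The proofs apply Hilbert reciprocity to values of modular polynomials.
\end{abstract}

\maketitle

\section{Introduction}

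Let $E$ and $E'$ be elliptic curves defined over $\Q$. We call a prime $p$ \emph{good} if $p\geq 5$ and both curves have good reduction at $p$. For such a prime, let $a_p$ and $a'_p$ be the Frobenius traces of the reductions $E_p$ and $E'_p$. By \cite{Tat66}, the reductions are isogenous over $\F_p$ precisely when $a_p=a'_p$, that is, when they have the same number of points. We say that they are \emph{quadratic twists} if $a_p=\pm a'_p$.

When one of these relations holds on a set of primes of density $1$, it has a global cause. For isogeny this is the theorem of Faltings \cite{Fal83}, for quadratic twists it follows from work of Rajan \cite{Raj98} and Ramakrishnan \cite{Ram00}, and for geometric isogeny it is a case of a theorem of Khare and Larsen \cite{KL20}. Fit\'e \cite{Fit22} and Fit\'e and Perucca \cite{FP22} have determined up to which dimension the reductions of two abelian varieties detect quadratic and polyquadratic twists. Their subject is thus the field over which a geometric isogeny is defined.

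At the other extreme, one expects the same relations to hold at infinitely many primes with no global cause at all. Charles \cite[Thm.\ 1.1]{Cha18} proved that any two elliptic curves over a number field have \emph{geometrically} isogenous reductions at infinitely many primes. His theorem has been extended to K3 surfaces in \cite{SSTT22} and made quantitative in \cite{Low26}. The heuristic that motivates it (see the introduction of \cite{Cha18}) predicts more. The equality $a_p=a'_p$ should occur with probability about $p^{-1/2}$, so that $E_p$ and $E'_p$ should be isogenous \emph{over $\F_p$} infinitely often. The Arakelov theoretic method of \cite{Cha18} does not distinguish $a_p=a'_p$ from $a_p=-a'_p$, since it only involves the $j$-invariants. Nor can a congruence exclude the second relation, since complex conjugation has trace zero on both Tate modules.

In this article we establish the prediction for almost all quadratic twists of every pair. For a squarefree integer $d$, let $E'_d$ be the twist of $E'$ by $\Q(\sqrt d)$.

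\begin{thm}\label{theorem: main}
Let $E$ and $E'$ be elliptic curves defined over $\Q$. Let $\Dc$ be the set of squarefree integers $d$ such that
$$
\#E(\F_p)=\#E'_d(\F_p)
$$
holds for only finitely many primes $p$. Then $\Dc$ has density zero, and all its elements have the same sign.
\end{thm}

In particular, at least one of $E'$ and $E'_{-1}$ has the same number of points as $E$ modulo infinitely many primes. Twisting by $-1$ preserves the naive height, so the prediction holds for at least half of all pairs ordered by height. We know of no earlier result of this kind for curves without CM that are not geometrically isogenous. The full prediction is that $\Dc$ is empty, and this we do not prove.

Theorem \ref{theorem: main} is deduced from a study of the sets
$$
\Pc=\{p \text{ good}: a_p=\pm a'_p\}\,,\qquad \Po=\{p\in \Pc: a_p\neq 0\}\,.
$$
The first step is the following refinement of the theorem of Charles over $\Q$, whose proof is independent of his.

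\begin{thm}\label{theorem: inert}
Suppose that neither $E$ nor $E'$ has $j$-invariant $1728$. Then, for every imaginary quadratic field, infinitely many primes of $\Pc$ are inert in that field.
\end{thm}

The primes given by \cite{Cha18} or by Theorem \ref{theorem: inert} could a priori all be supersingular. The second step produces ordinary ones, and has the following consequence.

\begin{thm}\label{theorem: ordinary}
Suppose that neither $E$ nor $E'$ has CM. If $\Po$ is nonempty, then it is infinite. In particular, $\Po$ is infinite for $100\%$ of the pairs $(E,E')$ ordered by height.
\end{thm}

The use of a reciprocity law to force new prime divisors in the values of a modular function goes back to the proof by Elkies \cite{Elk87} of the infinitude of supersingular primes; see \cite{Wan26} and \cite{Inf26} for recent developments of his method. We apply Hilbert reciprocity to the values $\Phi_N(j(E),j(E'))$ of the modular polynomials. In \S\ref{section: preliminaries}, we recall the formula for the valuations of these numbers, and we show that for suitable $N$ the primes that we wish to avoid occur with even multiplicity. In \S\ref{section: local}, we study their square classes at the remaining places. The key point is that, whatever the reduction at $p$ is, a suitable difference of two Hecke correspondences of $p$-power degree puts the square class in $\Q_p$ under control, while the sign can still be changed. This yields Theorem \ref{theorem: inert} in \S\ref{section: inert}. In \S\ref{section: ordinary}, an ordinary prime plays the role of the real place, through its Serre--Tate parameters. We complete the proof of Theorem \ref{theorem: main} in \S\ref{section: proof}.

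\subsection*{Notation and terminology.} We write $j$ and $j'$ for the $j$-invariants of $E$ and $E'$, and $\overline E_p$ for the base change of $E_p$ to $\overline\F_p$. The valuation $v_p$ of $\overline\Q_p$ satisfies $v_p(p)=1$. An integer $N$ is \emph{exactly divisible} by a prime $r$ if $v_r(N)=1$. We write $(\cdot,\cdot)_v$ for the quadratic Hilbert symbol at a place $v$ of $\Q$. If $g$ is a function and $D=\sum n_z[z]$ is a divisor, then $g(D)$ means $\prod g(z)^{n_z}$, and products over the points of a divisor are taken with multiplicities. In all lemmas and propositions, $E$ and $E'$ are assumed not to be geometrically isogenous.

\section{Preliminaries}\label{section: preliminaries}

\subsection{Values of modular polynomials}
Let $\Phi_N\in\Z[X,Y]$ be the modular polynomial for cyclic isogenies of degree $N$, with $\Phi_1=Y-X$. It is monic in $Y$, symmetric for $N\geq 2$, and of even degree in $Y$ for $N\geq 3$. Let $C_N[z]$ be the divisor of roots of $\Phi_N(z,Y)$, and extend $C_N$ linearly to divisors. We have $C_{MN}=C_MC_N$ for $M$ and $N$ coprime, and $C_{p^n}$ is a monic polynomial of degree $n$ in $C_p$ with integer coefficients. Define the nonzero rational numbers
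$$
b_N=\Phi_N(j,j')\,,\qquad c_N=\prod_{e^2\mid N}b_{N/e^2}\,.
$$
For $M$ and $N$ coprime we have
\begin{equation}\label{equation: first}
b_{MN}=\prod_{z\in C_M[j]}\Phi_N(z,j')\,.
\end{equation}
If moreover $M,N\geq 2$, then by symmetry
\begin{equation}\label{equation: second}
b_{MN}=\prod_{z'\in C_N[j']}\Phi_M(j,z')=\prod_{z\in C_M[j]}\ \prod_{z'\in C_N[j']}(z-z')\,.
\end{equation}

Let $p$ be a good prime, $W$ the ring of Witt vectors of $\overline\F_p$, and
$$
L=L_p=\Hom(\overline E_p,\overline E'_p)\,.
$$
For a nonzero $f\in L$, let $w(f)$ be the largest $n\geq 1$ such that $f$ lifts to a homomorphism from $E$ to $E'$ over $W/p^n$. It is finite because $E$ and $E'$ are not geometrically isogenous. By the Serre--Tate theorem, $w(ef)=w(f)$ for every integer $e$ prime to $p$. We set $w(f)=0$ for $f\in L\otimes\Q$ outside $L$.

On the universal deformation space of the pair $(\overline E_p,\overline E'_p)$, the divisor of $\prod_{e^2\mid N}\Phi_{N/e^2}$ is the sum, over the isogenies $f$ of degree $N$ modulo $\pm1$, of the divisors along which $f$ lifts (see \cite{GK93} and \cite[Lem.\ 4.1]{Gor07}). Therefore
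\begin{equation}\label{equation: valuation c}
v_p(c_N)=\sum_{f\in L/\pm1,\ \deg f=N}w(f)\,.
\end{equation}
Let $L(N)$ be the set of $f\in L$ of degree $N$ that are divisible in $L$ by no prime other than $p$. M\"obius inversion gives
\begin{equation}\label{equation: valuation b}
v_p(b_N)=\sum_{f\in L(N)/\pm1}\bigl(w(f)-w(f/p)\bigr)\,.
\end{equation}

Since both curves are defined over $\Z_p$, the Frobenius automorphism $\sigma$ of $W$ acts on $L$ and preserves $\deg$ and $w$. This action has finite order and satisfies $f^\sigma\pi=\pi'f$, where $\pi$ and $\pi'$ are the Frobenius endomorphisms of $E_p$ and $E'_p$.

Suppose that $L\neq 0$. Then either $a_p=a'_p=0$, or both reductions are ordinary. In the second case $L\otimes\Q$ is a line over the \emph{Frobenius field} $k=\Q(\pi)$, and $\sigma$ acts as multiplication by a root of unity $\zeta\in k$. Any nonzero $f\in L$ identifies $\pi'$ with $\zeta\pi$. As $\overline\pi/\pi$ is not a root of unity, we have $p\in\Pc$ if and only if $\zeta=\pm1$.

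\subsection{Serre--Tate parameters}

\begin{lem}\label{lemma: ST}
Let $p$ be a good prime such that $L\neq0$ and the reductions are ordinary. There are $t,t'\in pW$, additive maps $x,y\colon L\to\Z_p$, and an isomorphism $\gamma\mapsto(\gamma_1,\gamma_2)$ from $k\otimes\Q_p$ to $\Q_p^2$ with the following properties.
\begin{enumerate}[i)]
\item For nonzero $f\in L$, we have $\deg f=x(f)y(f)$ and $w(f)=v_p\bigl(y(f)t-x(f)t'\bigr)$.
\item For $\gamma\in\End(\overline E_p)$, we have $x(f\gamma)=\gamma_1x(f)$ and $y(f\gamma)=\gamma_2y(f)$. In particular, $(x,y)$ induces an isomorphism $L\otimes\Q_p\simeq\Q_p^2$.
\item If $p\in\Pc$ and neither $E$ nor $E'$ has CM, then $tt'\neq0$ and $t'/t\in\Q_p$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\alpha$ and $\alpha'$ generate the physical $p$-adic Tate modules of $\overline E_p$ and $\overline E'_p$. Define $x$ and $y$ by $f(\alpha)=x(f)\alpha'$ and $f^\vee(\alpha')=y(f)\alpha$. Let $t$ and $t'$ be the logarithms of the Serre--Tate parameters $q(E;\alpha,\alpha)$ and $q(E';\alpha',\alpha')$. By \cite[Thm.\ 2.1]{Kat81}, $f$ lifts to $W/p^n$ if and only if
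$$
q(E;\alpha,f^\vee(\alpha'))\equiv q(E';f(\alpha),\alpha')\pmod{p^n}\,.
$$
This gives i). For ii), let $\gamma_1$ and $\gamma_2$ be the scalars by which $\gamma$ and $\overline\gamma$ act on $\alpha$.

If $t=0$, then $E$ is the canonical lift of $\overline E_p$ and has CM; the same applies to $t'$. The Serre--Tate parameter is compatible with the action of $\sigma$, so $t^\sigma=\lambda^2t$, where $\lambda$ is the unit root of $T^2-a_pT+p$. If $a'_p=\pm a_p$, then $t'$ satisfies the same equation, and iii) follows.
\end{proof}

\subsection{Primes of even multiplicity}

\begin{lem}\label{lemma: not in P}
Let $p\notin\Pc$ be a good prime, and let $r\neq p$ be a prime such that $p$ is not a square in $\Q_r$. Suppose that $N$ is divisible by $r$, and by $8$ if $r=2$. Then $v_p(b_N)$ is even.
\end{lem}

\begin{proof}
By \eqref{equation: valuation b} we may assume that $L(N)$ is nonempty. The reductions are then ordinary and $\zeta\neq\pm1$. Hence $\Oc=\Z[\zeta]$ is $\Z[i]$ or $\Z[\zeta_3]$, and $L=f_0\Oc$ for some $f_0$. The elements of $L$ that lift to $W/p^n$ form a $\sigma$-stable subgroup, which has $p$-power index by Lemma \ref{lemma: ST}. So the term of \eqref{equation: valuation b} attached to $f_0\beta$ only depends on the ideal generated by $\beta$ in $\Oc\otimes\Z_p$. If $\Oc=\Z[i]$, the terms attached to $f$ and $fi$ are equal, and the sum is even.

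Suppose that $\Oc=\Z[\zeta_3]$. Then $p\equiv1\pmod 3$, and so $r\neq3$. The set $L(N)/\pm1$ maps three to one onto the set of ideals of $\Oc$ of norm $N/\deg f_0$ that are divisible by no rational prime other than $p$. If $r$ divides $N/\deg f_0$, then $r$ must split as $\mathfrak r\overline{\mathfrak r}$, and each of these ideals is divisible by exactly one of $\mathfrak r$ and $\overline{\mathfrak r}$. Exchanging $\mathfrak r$ and $\overline{\mathfrak r}$ shows that the sum is even.

It remains to exclude that $s=v_r(N)$ equals $v_r(\deg f_0)$. Put $R_a=\Z_r+r^a\Oc\otimes\Z_r$. As lattices in a free $k\otimes\Q_r$-module of rank one, the $r$-adic Tate modules of $E_p$ and $E'_p$ are isomorphic to $R_a$ and $R_b$ for some $a,b\geq0$. By \cite{Tat66}, we have
$$
L\otimes\Z_r=\{\beta:\beta R_a\subseteq R_b\}=\begin{cases}R_b&\text{if } a\geq b,\\ r^{b-a}R_a&\text{if } a\leq b.\end{cases}
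$$
This is an $\Oc$-module only if $\min(a,b)=0$, and the least valuation of the degree on it is $|a-b|$. Hence $\max(a,b)=s$, and one of $\pi,\pi'$ lies in $R_s$. Taking norms, we find that $p$ is a square modulo $r^s$. It is then a square in $\Q_r$, a contradiction.
\end{proof}

\begin{lem}\label{lemma: supersingular}
Let $p$ be a good prime with $a_p=a'_p=0$, and let $q$ be an odd prime with $\leg{-p}{q}=-1$. If $N$ is exactly divisible by $q$, then $v_p(c_N)$ is even.
\end{lem}

\begin{proof}
Since $\pi^2=-p$ and $\pi'^2=-p$, the automorphism $\sigma$ is an involution of $L$. By \eqref{equation: valuation c}, it suffices to show that no $f$ of degree $N$ satisfies $f^\sigma=\pm f$. The kernel of such an $f$ would meet $\overline E_p[q]$ in a line stable under $\pi$. The eigenvalue of $\pi$ on this line would be a square root of $-p$ in $\F_q$.
\end{proof}

\section{Local square classes}\label{section: local}

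In this section $p$ is an arbitrary prime, not necessarily good.

\subsection{Units on a residue disc}
Let $R=\Z_p[[t]]$, where $t$ is a coordinate on the residue disc of $j$ in the projective line. Thus $t=X-j_0$ for any $j_0\in j+p\Z_p$ if $j\in\Z_p$, and $t=1/X$ otherwise. All the points of $C_{p^n}[j]$ lie in this disc. This follows from Kronecker's congruence
$$
\Phi_p(X,Y)\equiv(X^p-Y)(X-Y^p)\pmod p
$$
if $j\in\Z_p$, and from the isogeny invariance of potentially good reduction otherwise. The second part of the next lemma adapts the contraction property of Coleman's norm operator \cite{Col79}.

\begin{lem}\label{lemma: disc}
The following hold.
\begin{enumerate}[i)]
\item If $p$ is odd, then $g(C_{p^n}[j])$ is a square in $\Q_p$ for all $g\in R^\times$ and $n\geq1$.
\item If $p=2$ and $j\notin2\Z_2$, then there exist $m>n\geq3$ such that $g(C_{2^m}[j]-C_{2^n}[j])$ is a square in $\Q_2$ for all $g\in R^\times$.
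\end{enumerate}
\end{lem}

\begin{proof}
In case i), the number $g(C_{p^n}[j])$ is a unit of $\Z_p$ congruent modulo $p$ to an even power of $g(j)$.

In case ii), take $j_0=-3375$ if $j\in\Z_2$, and let $\m=(2,t)$. The coordinates of the three points of $C_2[X]$ are the roots of a polynomial
$$
Y^3-e_1Y^2+e_2Y-e_3\equiv(Y-t^2)(Y^2-t)\pmod 2
$$
with $e_i\in R$ and $e_3(0)=0$. For $j\in\Z_2$, this follows from Kronecker's congruence and from the fact that the curve with invariant $-3375$ has an endomorphism of degree $2$. For $j\notin\Z_2$, it follows from the fact that the quotients of the Tate curve with parameter $q$ have parameters $q^2$ and $\pm q^{1/2}$. Hence $e_1,e_2\in\m$ and $e_3\in\m^2$.

For $h\in R$, let $\Tr h$, $e_2(h)$ and $\Nc h$ be the elementary symmetric functions of the values of $h$ at the three roots. They lie in $R$, and $(\Nc g)(z)=g(C_2[z])$. By Newton's identities, $\Tr(t^n)\in\m^2$ for all $n\geq2$, and thus $\Tr(\m^2)\subseteq\m^2$. Moreover $e_2(h)\in\m$ for $h\in\m$. The identity
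$$
\Nc(1+2h)=1+2\Tr h+4e_2(h)+8\Nc h
$$
shows that $\Nc$ preserves the groups $1+2R$ and $1+2\m^2$. Their quotient is finite, so $\Nc^a$ and $\Nc^b$ agree on it for some $a>b$. We also have $\Nc g\equiv g(t^2)g(t)\equiv g^3\pmod2$. Therefore, if $P(T)=(T-3)(T^a-T^b)$, the endomorphism $P(\Nc)$ maps $R^\times$ into $1+2\m^2$. Evaluating at $j$, we get
$$
g\bigl(P(C_2)U[j]\bigr)\in1+8\Z_2\qquad\text{for all } g\in R^\times \text{ and } U\in\Z[C_2]\,.
$$
It now suffices to choose $m>n\geq3$ such that $C_{2^m}$ and $C_{2^n}$ have the same image in the finite ring $\Z[C_2]/(2,P(C_2))$.
\end{proof}

\subsection{Potentially good reduction of at least one curve}
If $j,j'\in\Z_p$ reduce to the invariants of isogenous ordinary curves over $\overline\F_p$, we say that an odd prime $\ell\neq p$ is \emph{suitable for $p$} if no isogeny between these curves has degree exactly divisible by $\ell$. For all other $p$, every odd prime $\ell\neq p$ is declared suitable.

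\begin{prop}\label{proposition: potentially good}
Suppose that $j$ or $j'$ lies in $\Z_p$, and let $\ell$ be suitable for $p$. There exist $m>n\geq3$ such that $b_{p^mN}/b_{p^nN}$ is a square in $\Q_p$ for every $N$ that is prime to $p$ and exactly divisible by $\ell$.
\end{prop}

\begin{proof}
Suppose first that $j$ and $j'$ are not both integral with supersingular reduction. After possibly exchanging the curves, we have $j'\in\Z_p$, and $j$ is nonintegral or has ordinary reduction. By \eqref{equation: first}, we have $b_{p^nN}=g(C_{p^n}[j])$ with $g=\Phi_N(X,j')$. If $j\in\Z_p$, then $g\in R^\times$, because there is no isogeny of degree $N$ between the reductions. If $j\notin\Z_p$, then $g$ is the product of an element of $R^\times$ and an even power of $X$. In both cases we conclude by Lemma \ref{lemma: disc}.

Now suppose that both reductions are supersingular. A power of Frobenius then acts as a scalar on the torsion of order prime to $p$. So there is a finite extension $F/\Q_p$ whose ring of integers $\Oc_F$ contains the points of $C_N[j']$ for all $N$ prime to $p$. We claim that, for all large $n$,
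\begin{equation}\label{equation: far}
v_p(y-z)<1\qquad\text{for all } y\in\Oc_F \text{ and } z\in C_{p^n}[j]\,.
\end{equation}

Let $h(z)\in(0,1]$ be the truncated valuation of the Hasse invariant of a curve with invariant $z$ and good supersingular reduction. The theorem of Katz and Lubin (\cite[Thm.\ 3.10.7]{Kat73}, \cite[Thm.\ 3.3]{Buz03}) describes $h$ along a chain of $p$-isogenies with cyclic composite: it is multiplied by $p$ during some initial steps, then at most two further steps occur, and each subsequent step divides it by $p$. The number of initial steps is bounded in terms of $h(j)$. Hence $h(z)$ tends to $0$ uniformly on $C_{p^n}[j]$ as $n$ grows.

The twelfth power of the Hasse invariant divided by $\Delta^{p-1}$ is a polynomial in the $j$-invariant over $\F_p$. Let $H\in\Z_p[X]$ be a lift of it, and let $e$ be the ramification index of $F$. For $n$ large and $z\in C_{p^n}[j]$, we have $v_p(H(z))=12h(z)\in(0,1/e)$. If $v_p(y-z)\geq1$, then $v_p(H(y))$ lies in the same interval, which is impossible for $y\in\Oc_F$. This proves \eqref{equation: far}.

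Let $F'$ be an intermediate field of $F/\Q_p$, and let $y,y'\in\Oc_{F'}$ be congruent modulo $p^4$. By \eqref{equation: far}, the quotient
$$
\frac{\Phi_{p^n}(j,y')}{\Phi_{p^n}(j,y)}=\prod_{z\in C_{p^n}[j]}\Bigl(1+\frac{y'-y}{y-z}\Bigr)
$$
is congruent to $1$ modulo $p^3$, and hence is a square in $F'$. So the map $\Oc_{F'}\to F'^\times/F'^{\times2}$ induced by $\Phi_{p^n}(j,Y)$ factors through the finite set $\Oc_{F'}/p^4$. There are thus $m>n\geq3$ inducing the same maps for all $F'$. By \eqref{equation: second}, the quotient $b_{p^mN}/b_{p^nN}$ is a product, over the Galois orbits in $C_N[j']$, of norms of squares.
\end{proof}

\subsection{Potentially multiplicative reduction of both curves}
Let $\rho>1$ be a real number. We say that a statement holds \emph{for $(\ell_1,\ell_2)$ near $\rho$} if it holds for all pairs of sufficiently large primes with $\ell_1/\ell_2$ sufficiently close to $\rho$. By the prime number theorem, there are such pairs with $\ell_1/\ell_2$ on either side of $\rho$.

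\begin{prop}\label{proposition: multiplicative}
Suppose that $j,j'\notin\Z_p$. There exist $m>n\geq3$ such that, for every $N$ prime to $p$ and every irrational $\rho>1$, the class of
$$
b_{p^mN\ell_1\ell_2}/b_{p^nN\ell_1\ell_2}
$$
in $\Q_p^\times/\Q_p^{\times2}$ is constant for $(\ell_1,\ell_2)$ near $\rho$.
\end{prop}

\begin{proof}
Let $J(x)=x^{-1}+744+\cdots$ be the invariant of the Tate curve with parameter $x$. Then $R=\Z_p[[x]]$ and
$$
J(x)-J(y)=(x^{-1}-y^{-1})\,u(x,y)\,,\qquad u\in1+xy\,\Z[[x,y]]\,.
$$
Insert this in the double product \eqref{equation: second} for $b_{p^nN\ell_1\ell_2}$. The factors $u$ contribute $g(C_{p^n}[j])$, where $g\in R^\times$ does not depend on $n$. By Lemma \ref{lemma: disc}, we can choose $m$ and $n$ so that their contribution to the quotient in the statement is always a square.

Let $\Sigma$ be the multiset of pairs $(x,y)$ formed by the Tate parameters of a point of $C_{p^n}[j]$ and a point of $C_N[j']$. The correspondence $C_{\ell_1\ell_2}$ sends the parameter $y$ to the $d$-th roots of $y^a$, for $ad=\ell_1\ell_2$. So the remaining factors contribute
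\begin{equation}\label{equation: Tate}
\prod_{ad=\ell_1\ell_2}\ \prod_{(x,y)\in\Sigma}(x^{-d}-y^{-a})\,.
\end{equation}
The four quotients $a/d$ are respectively very large, very small, close to $\rho$, and close to $1/\rho$, while the finitely many numbers $v_p(x)/v_p(y)$ are positive and rational. Hence, for each of the four factorisations, the number $d\,v_p(x)-a\,v_p(y)$ has constant sign and absolute value at least $3$ for $(\ell_1,\ell_2)$ near $\rho$. Let $\Sigma^+$ and $\Sigma^-$ be the Galois stable parts of $\Sigma$ where it is positive and negative. As $a$ and $d$ are odd, the inner product in \eqref{equation: Tate} has the square class of
$$
\prod_{\Sigma^+}x\cdot\prod_{\Sigma^-}(-y)\in\Q_p^\times\,,
$$
which is constant. The same applies with $m$ in place of $n$.
\end{proof}

\subsection{The real place}

\begin{prop}\label{proposition: real}
Suppose that $j,j'\neq1728$. Let $U=\prod_pU_p$ be a finite product, where $U_p\in\Z[C_p]$ is monic and $U_2$ has degree at least $3$. Put
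$$
A(\ell_1,\ell_2)=\prod_{z\in C_{\ell_1\ell_2}U[j]}(j'-z)\in\Q^\times\,.
$$
There exist an irrational $\rho>1$ and $\epsilon\in\{\pm1\}$ such that, for $(\ell_1,\ell_2)$ near $\rho$, the sign of $A(\ell_1,\ell_2)$ is that of $\epsilon\,(\ell_1/\ell_2-\rho)$.
\end{prop}

\begin{proof}
For $y>0$, let $J_+(y)$ and $J_-(y)$ be the values of the modular invariant at $iy$ and at $(1+iy)/2$. We have $J_\pm(y)=J_\pm(1/y)$. On $[1,\infty)$, the function $J_+$ increases from $1728$ to $+\infty$, and $J_-$ decreases from $1728$ to $-\infty$.

The group ring $\Lambda=\F_2[\R_{>0}^\times]$ is a domain. Write $\langle y\rangle=[y]+[1/y]\in\Lambda$, and note that $\langle y\rangle$ is transcendental over $\F_2$ for $y\neq1$. Define an additive map $\theta$ from the divisors on $\C$ to $\Lambda^2$ by
$$
\theta[J_+(y)]=(\langle y\rangle,0)\,,\qquad\theta[J_-(y)]=(0,\langle y\rangle)\,,\qquad\theta[z]=0\ \text{ for } z\notin\R\,.
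$$
It vanishes on the divisors $[z]+[\overline z]$. Modulo these, for odd $p$ we have
\begin{align*}
C_p[J_\pm(y)]&\equiv[J_\pm(py)]+[J_\pm(y/p)]\,,\\
C_2[J_+(y)]&\equiv[J_+(2y)]+[J_+(y/2)]+[J_-(y)]\,,\\
C_2[J_-(y)]&\equiv[J_+(y)]\,.
\end{align*}
Thus, for a divisor $D$ invariant under complex conjugation,
$$
\theta(C_pD)=\langle p\rangle\,\theta(D)\,,\qquad\theta(C_2D)=\theta(D)\begin{pmatrix}\langle2\rangle&1\\1&0\end{pmatrix}.
$$
A monic polynomial of degree $n\geq3$ in this matrix has as entries monic polynomials in $\langle2\rangle$, of degrees $n$, $n-1$, $n-1$ and $n-2$. Since exactly one component of $\theta[j]$ is nonzero, both components of $\theta(U[j])$ are nonzero.

Write $j'=J_\pm(y')$ with $y'>1$, and let $\xi$ be the corresponding component of $\theta(U[j])$. The support of $\xi$ is stable under inversion and has even cardinality. The divisor $C_{\ell_1\ell_2}U[j]$ has even degree, so the numbers of its real points on the two sides of $j'$ have the same parity. Counting on the side that does not contain $1728$, we find that $A(\ell_1,\ell_2)$ has sign $(-1)^\nu$, where $\nu$ is the number of elements larger than $y'$ in the support of $\xi\langle\ell_1\rangle\langle\ell_2\rangle$. For large $\ell_1$ and $\ell_2$, this gives
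$$
\nu\equiv\#\{y\in\supp\xi:y\ell_1/\ell_2>y'\}+\#\{y\in\supp\xi:y\ell_2/\ell_1>y'\}\pmod2\,.
$$
Let $y_1$ be the largest element of $\supp\xi$, and put $\rho=y_1y'$. For $(\ell_1,\ell_2)$ near $\rho$, the second set is empty. The first one contains all the elements of $\supp\xi$ other than $1/y_1$, and it contains $1/y_1$ if and only if $\ell_1/\ell_2>\rho$.

Finally, write $j=J_+(y_0)$ or $j=J_-(y_0)$. Then $y_1$ is a rational multiple of $y_0$ or of $1/y_0$. If $\rho$ were rational, the same would hold for $y'$, and $E$ and $E'$ would be geometrically isogenous.
\end{proof}

\section{Primes inert in an imaginary quadratic field}\label{section: inert}

In this section we prove Theorem \ref{theorem: inert}. Let the field be $\Q(\sqrt\delta)$, with $\delta<0$ squarefree.

Suppose first that $E$ and $E'$ are geometrically isogenous. If they do not have CM, then $E'$ is isogenous to a quadratic twist of $E$, and $\Pc$ contains all but finitely many primes. If they have CM, then $a_p=a'_p=0$ at the infinitely many good primes that are inert both in the CM field and in $\Q(\sqrt\delta)$.

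Now suppose that they are not geometrically isogenous and that the theorem fails. Let $S$ be a finite set of primes containing those that are not good, those that divide $\delta$, and those of $\Pc$ that are inert in $\Q(\sqrt\delta)$. There is a prime $\ell_0\notin S$ that is suitable for all $p\in S$. Indeed, finitely many positive definite binary degree forms are involved, and they are all anisotropic modulo any prime congruent to $-1$ modulo four times the product of their discriminants.

For $p\in S$, let $m_p>n_p\geq3$ be given by Proposition \ref{proposition: potentially good} (with $\ell=\ell_0$) or by Proposition \ref{proposition: multiplicative}, whichever applies. Apply Proposition \ref{proposition: real} to
$$
U=C_{\ell_0}\prod_{p\in S}\bigl(C_{p^{m_p}}-C_{p^{n_p}}\bigr)\,,
$$
and let $A=A(\ell_1,\ell_2)$ and $\rho$ be as in its statement. Then $A$ is a product of numbers $b_N^{\pm1}$, where
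$$
N=\ell_0\ell_1\ell_2\prod_{p\in S}p^{e_p}\,,\qquad e_p\in\{m_p,n_p\}\,.
$$
We compute the symbols $(\delta,A)_p$ for $(\ell_1,\ell_2)$ near $\rho$.

Let $p\in S$. Group in pairs the factors of $A$ that only differ in $e_p$. Propositions \ref{proposition: potentially good} and \ref{proposition: multiplicative} show that the class of $A$ in $\Q_p^\times/\Q_p^{\times2}$ is constant, and hence so is $(\delta,A)_p$.

Let $p\notin S$. Then $(\delta,A)_p=\leg{\delta}{p}^{v_p(A)}$. If $\leg{\delta}{p}=-1$, then $p\notin\Pc$, and by quadratic reciprocity there is a prime $r\mid2\delta$ such that $p$ is not a square in $\Q_r$. As $r^3$ divides every $N$ above, $v_p(A)$ is even by Lemma \ref{lemma: not in P}. Thus $(\delta,A)_p=1$.

By Hilbert reciprocity, $(\delta,A)_\infty$ is constant for $(\ell_1,\ell_2)$ near $\rho$. Since $\delta<0$, this symbol is the sign of $A$, and we have contradicted Proposition \ref{proposition: real}.\qed

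\section{Ordinary primes}\label{section: ordinary}

Throughout this section, neither $E$ nor $E'$ has CM. For $p\in\Po$, put $D_p=a_p^2-4p$, and note that $p\nmid D_p$.

\subsection{From one prime to infinitely many}

\begin{defi}
A good prime $q$ is \emph{auxiliary} if $L_q=0$ and $q$ is a square in $\Q_r$ for every prime $r$ that is not good.
\end{defi}

By quadratic reciprocity, the second condition says that $-1$ and all the primes that are not good are squares modulo $q$. If $E$ and $E'$ are not geometrically isogenous, the first condition holds on a set of density $1$, because the primes at which their Frobenius fields coincide have density zero by \cite{KPR16}.

\begin{prop}\label{proposition: seed}
Let $p_0\in\Po$, and let $Q$ be a product of distinct auxiliary primes $q$, each satisfying $\leg{D_{p_0}}{q}=1$. If $\leg{Q}{p_0}=-1$, then $\leg{Q}{p}=-1$ for infinitely many $p\in\Po$.
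\end{prop}

\begin{proof}
Suppose that the set $S$ of $p\in\Po$ with $\leg{Q}{p}=-1$ is finite. We first show that, if $N$ is exactly divisible by every prime $q\mid Q$, then
\begin{equation}\label{equation: even}
\sum_{p\in S}v_p(c_N)\equiv0\pmod2\,.
\end{equation}
The symbol $(Q,c_N)_v$ is trivial at the real place and at the primes that are not good, since $Q$ is a square there. Let $q\mid Q$. Then $c_N$ is a product of numbers $b_{qM}$ with $q\nmid M$. As $L_q=0$, the polynomial $\Phi_M(X,j')$ is a unit on the residue disc of $j$ at $q$. So $b_{qM}$ is a square in $\Q_q$ by \eqref{equation: first} and Lemma \ref{lemma: disc}, and $(Q,c_N)_q=1$. At any other prime $p$, the symbol is $\leg{Q}{p}^{v_p(c_N)}$. If $\leg{Q}{p}=-1$, then $p$ and $-p$ are nonresidues modulo some $q\mid Q$. If in addition $p\notin S$, then $v_p(c_N)$ is even by Lemma \ref{lemma: not in P} or Lemma \ref{lemma: supersingular}. Hence \eqref{equation: even} follows from Hilbert reciprocity.

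We now construct an integer $N=N_0\ell$ that violates \eqref{equation: even}. Let $k=\Q(\sqrt{D_{p_0}})$, and let $S_0$ be the set of primes in $S$ with Frobenius field $k$. For each $p\in S\setminus S_0$, choose a prime $r_p\nmid2p_0Q$ such that $\leg{D_{p_0}}{r_p}=1$ and the degree form on $L_p$ is anisotropic modulo $r_p$. This is possible because the Frobenius fields at $p$ and $p_0$ differ. Let $e$ be the product of the conductors of the orders $\End(\overline E_p)$ for $p\in S_0$, and put
$$
\Omega=1+p_0e\,\Z_{p_0}\,.
$$

Apply Lemma \ref{lemma: ST} at $p_0$, and write $v=v_{p_0}$ and $L=L_{p_0}$. For nonzero $f\in L$, put
$$
s(f)=\frac{x(f)\,t'}{y(f)\,t}\in\Q_{p_0}^\times\,,\qquad\text{so that}\qquad w(f)=v\bigl(y(f)t\bigr)+v\bigl(1-s(f)\bigr)\,.
$$
The condition $s(f)\in\Omega$ defines a nonempty open subset of $L\otimes\Z_{p_0}$. If $r$ is a prime factor of $Q$ or one of the $r_p$, then $\Z_r[\pi]\simeq\Z_r^2$, and by \cite{Tat66} the degree form on $L\otimes\Z_r$ is the product of two coordinates. By the Chinese remainder theorem, there is $f_0\in L$ with $s(f_0)\in\Omega$ whose degree $N_0$ is exactly divisible by all these primes $r$.

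We claim that, for every $f\in L$ of degree $N_0$,
\begin{equation}\label{equation: distinct}
s(f)s(f_0)\neq1\,,\qquad\text{and}\qquad s(f)\neq s(f_0)\ \text{ unless } f=\pm f_0\,.
\end{equation}
Write $(x,y)$ and $(x_0,y_0)$ for the coordinates of $f$ and $f_0$. As $xy=x_0y_0=N_0$, we have $s(f)=x^2t'/(N_0t)$, which proves the second assertion. If $s(f)s(f_0)=1$, then $xx_0t'=\epsilon N_0t$ for a sign $\epsilon$. Hence $xt'=\epsilon y_0t$ and $x_0t'=\epsilon yt$, and so
$$
(x+\epsilon x_0)\,t'=(y+\epsilon y_0)\,t\,.
$$
Since $w$ is finite on the nonzero elements of $L$, this forces $f=-\epsilon f_0$. But then $x_0t'=-y_0t$, that is, $s(f_0)=-1$. This contradicts $s(f_0)\in\Omega$, and the claim is proved.

Consider the function
$$
G(u)=\sum_{f\in L/\pm1,\ \deg f=N_0}\Bigl(v\bigl(1-s(f)u\bigr)+v\bigl(1-s(f)/u\bigr)\Bigr)\,,
$$
which is defined and locally constant on the complement of a finite subset of $\Omega$. By \eqref{equation: distinct}, all its terms except $v(1-s(f_0)u)$ are constant in a neighbourhood of $1/s(f_0)$. Hence there is $u\in\Omega$ such that $G(u)$ is odd.

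By Dirichlet's theorem for the ray classes of $k$, there are elements $\gamma\in1+e\Oc_k$, of arbitrarily large prime norm $\ell$, that are arbitrarily close to $1$ in $\Oc_k\otimes\Z_p$ for $p\in S_0\setminus\{p_0\}$, and such that $(\gamma_1,\gamma_2)$ is arbitrarily close to $(u,1)$ at $p_0$. These conditions are compatible because $u\in\Omega$. We compute the valuations of $c_{N_0\ell}$ by means of \eqref{equation: valuation c}.

If $p\in S\setminus S_0$, then $N_0\ell$ is exactly divisible by $r_p$, and so $v_p(c_{N_0\ell})=0$. If $p\in S_0$, then $\gamma$ and $\overline\gamma$ are endomorphisms of $\overline E_p$. For $\ell$ large, $L_p\otimes\Z_\ell$ is generated over $\Oc_k\otimes\Z_\ell$ by an element of degree prime to $\ell$. So every element of $L_p$ of degree $N_0\ell$ can be written in exactly one way as $f\gamma$ or $f\overline\gamma$, with $f\in L_p$ of degree $N_0$. Therefore
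$$
v_p(c_{N_0\ell})=\sum_{f\in L_p/\pm1,\ \deg f=N_0}\bigl(w(f\gamma)+w(f\overline\gamma)\bigr)\,.
$$
For $p\neq p_0$, Lemma \ref{lemma: ST} gives $w(f\gamma)=w(f\overline\gamma)=w(f)$, and the sum is even. For $p=p_0$, it shows that the sum is congruent to $G(\gamma_1/\gamma_2)=G(u)$ modulo $2$, and hence is odd. This contradicts \eqref{equation: even}.
\end{proof}

\subsection{Proof of Theorem \ref{theorem: ordinary}}
If $E$ and $E'$ are geometrically isogenous, then $\Po$ contains all but finitely many of the ordinary primes of $E$. Otherwise, let $p_0\in\Po$. By Dirichlet's theorem, there is an auxiliary prime $q\equiv1\pmod{8|D_{p_0}|}$ that is a nonresidue modulo $p_0$. Proposition \ref{proposition: seed} with $Q=q$ shows that $\Po$ is infinite.

For the last assertion, write the curves as $Y^2=X^3+aX+b$ and $Y^2=X^3+a'X+b'$. A prime $p\geq5$ lies in $\Po$ whenever the first equation defines an ordinary elliptic curve modulo $p$ and $(a',b')\equiv(u^2a,u^3b)$ for some $u\in\F_p^\times$. This holds for a proportion $\gg1/p$ of the residue classes modulo $p$. As $\sum1/p$ diverges, the pairs with $\Po$ empty have density zero by the Chinese remainder theorem. So do the pairs in which one curve has CM.\qed

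\section{Proof of Theorem \ref{theorem: main}}\label{section: proof}

We may assume that $\Dc$ is nonempty.

\subsection{First reductions}
The curves are not geometrically isogenous. Otherwise, for every $d$, the curves $E$ and $E'_d$ would become isogenous over a number field, and they would have the same number of points at almost all the primes that split completely in it.

There are only finitely many good primes with $a_p=a'_p=0$, since at almost all such primes $E$ and $E'_d$ both have $p+1$ points.

Neither curve has CM. Indeed, suppose that one of them has CM by $k$. Supersingular reduction only depends on the geometric isogeny class, so for the purpose of counting common supersingular primes we may replace a curve with invariant $1728$ by one with invariant $287496$. Theorem \ref{theorem: inert} then gives infinitely many primes of $\Pc$ inert in $k$. At these primes both traces vanish, which contradicts the previous paragraph.

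In particular $j,j'\neq1728$, and Theorem \ref{theorem: inert} holds with $\Po$ in place of $\Pc$.

\subsection{The sign}
Let $V=\Q^\times/\Q^{\times2}$, and let $B$ be the subgroup of the classes $\delta$ such that $\leg{\delta}{p}=1$ for all but finitely many $p\in\Po$. The Frobenius trace of $E'_d$ at a good prime $p\nmid d$ is $\leg{d}{p}a'_p$. Thus every $d\in\Dc$ satisfies
$$
\leg{d}{p}=-a_p/a'_p\qquad\text{for all but finitely many } p\in\Po\,,
$$
and so $\Dc$ is contained in a single coset of $B$. By Theorem \ref{theorem: inert}, the group $B$ contains no negative class. Hence all the elements of $\Dc$ have the same sign.

\subsection{The density}
Fix $n\geq1$, and let $V_0\subseteq V$ be generated by $-1$ and the primes that are not good. We claim that there are $p_1,\dots,p_n\in\Po$ whose classes are linearly independent modulo
$$
V_1=\langle V_0,D_{p_1},\dots,D_{p_n}\rangle\,.
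$$
If the classes of the $D_p$, for $p\in\Po$, generate a finite group, it suffices to take the $p_i$ distinct and large. Otherwise, choose them inductively so that $D_{p_i}$ does not lie in the group generated by $V_0$ and the $p_h,D_{p_h}$ with $h<i$, and so that $p_i$ divides none of the $p_hD_{p_h}$. Since $p_i\nmid D_{p_i}$, all the $2n$ classes $p_i,D_{p_i}$ are then independent modulo $V_0$. This proves the claim.

Let $\mathcal Q$ be the set of auxiliary primes $q$ with $\leg{D_{p_i}}{q}=1$ for all $i$. Up to a set of density zero, it is the set of primes modulo which all the elements of $V_1$ are squares. Let $H\subseteq V$ be the subgroup generated by $\mathcal Q$, and define
$$
\varphi\colon H\longrightarrow\{\pm1\}^n\,,\qquad\varphi(Q)=\Bigl(\leg{Q}{p_1},\dots,\leg{Q}{p_n}\Bigr)\,.
$$
By the claim, quadratic reciprocity and Dirichlet's theorem, $\varphi$ takes each value on a subset of $\mathcal Q$ of positive density. By Proposition \ref{proposition: seed}, it is trivial on $H\cap B$. It therefore extends to a homomorphism $\varphi\colon V\to\{\pm1\}^n$ that is trivial on $B$, and hence constant on $\Dc$.

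A theorem of Wirsing \cite{Wir67} asserts that a multiplicative function $g$ with values in $[-1,1]$ has mean value zero if $\sum_q(1-g(q))/q$ diverges, where $q$ runs over the primes. It applies to $g=\mu^2\cdot(\psi\circ\varphi)$, where $\mu$ is the M\"obius function and $\psi$ is any nontrivial character of $\{\pm1\}^n$. So every fibre of $\varphi$ has relative density $2^{-n}$ among the positive squarefree integers, and consequently also among the negative ones. Hence $\Dc$ has upper density at most $2^{-n}$. Since $n$ is arbitrary, $\Dc$ has density zero.\qed

\end{document}
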